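\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks]{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}

\newcommand{\eps}{\varepsilon}
\newcommand{\R}{\mathbb R}
\newcommand{\PP}{\mathbb P}
\newcommand{\EE}{\mathbb E}
\newcommand{\Airy}{\textup{Airy}_\beta}
\newcommand{\cI}{\mathcal I}
\newcommand{\cX}{\mathcal X}
\newcommand{\cL}{\mathcal L}
\newcommand{\cA}{\mathcal A}
\newcommand{\cE}{\mathcal E}
\newcommand{\q}{\mathfrak q}
\newcommand{\res}{\operatorname{res}}

\begin{document}

\title{Large deviations for the $\Airy$ process and the edge of the Gaussian $\beta$-ensemble}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
The $\Airy$ process is the soft edge limit of the Gaussian $\beta$-ensemble. It typically has about $\frac{2}{3\pi}\lambda^{3/2}$ points below a high level $\lambda$. We prove that for every $\beta>0$ its rescaled counting function satisfies a large deviation principle with scale $\lambda^3$. The rate function is the logarithmic energy predicted by Coulomb gas arguments. Such a principle was previously known for integer $\beta$.

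The same principle holds at the edge of the finite ensemble, on every scale between the microscopic and the macroscopic one. We also express the rate function for the number of points below a single level through elliptic integrals.

The proof adapts the block decomposition and change of measure that Holcomb and Valk\'o used for the $\textup{Sine}_\beta$ process. To treat all levels at once we prove a sum rule for families of periodic potentials, and we tilt the noise by a multi-soliton potential.
\end{abstract}

\section{Introduction}

The Gaussian $\beta$-ensemble of size $M$ consists of random points $x_1>\dots>x_M$ with joint density proportional to
\begin{equation}\label{ens}
\prod_{i<j}|x_i-x_j|^\beta\, e^{-\frac\beta4\sum_i x_i^2}.
\end{equation}
For $\beta=1,2,4$ these are the eigenvalues of the classical Gaussian matrix models. Ram\'{\i}rez, Rider and Vir\'ag \cite{RRV} identified the edge limit for all $\beta>0$. The variables $M^{1/6}(2\sqrt M-x_k)$, $k\ge1$, converge jointly in law to the eigenvalues $\Lambda_1<\Lambda_2<\dots$ of the stochastic Airy operator
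\begin{equation}\label{SAO}
-\frac{d^2}{dx^2}+x+\frac{2}{\sqrt\beta}B'(x),\qquad x\in[0,\infty).
\end{equation}
Here $B$ is a standard Brownian motion and the boundary condition is Dirichlet. We call $\{\Lambda_k\}$ the $\Airy$ process (the opposite sign is also common), and write $N_\beta(E)=\#\{k:\Lambda_k<E\}$. For large $\lambda$ the profile
\[
F_\lambda(E)=\lambda^{-3/2}N_\beta(\lambda E),\quad E\in\R,
\qquad\text{is close to}\qquad F_*(E)=\tfrac{2}{3\pi}E_+^{3/2}.
\]
This paper determines the asymptotic probability that it is close to some other function.

Let $\cX$ be the set of non-negative, non-decreasing, left-continuous functions on $\R$. We view it as a closed convex subset of $L^1_{\rm loc}(\R)$. Convergence in $\cX$ is the same as convergence at each continuity point of the limit. Define
\begin{equation}\label{defI}
\begin{gathered}
{}[u]^2=\iint_{\R^2}\Big(\frac{u(E)-u(E')}{E-E'}\Big)^2dE\,dE',\\
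\cI(F)=\frac14[F-F_*]^2+\int_{-\infty}^0\sqrt{|E|}\,F(E)\,dE .
\end{gathered}
\end{equation}

\begin{theorem}\label{thm:main}
Let $\beta>0$. As $\lambda\to\infty$, the profiles $F_\lambda$ satisfy a large deviation principle on $\cX$ with scale $\lambda^3$ and good rate function $\beta\cI$.
\end{theorem}

In other words, $\cI$ has compact sublevel sets, and for $O\subset\cX$ open and $K\subset\cX$ closed
\[
\liminf_{\lambda\to\infty}\frac{\log\PP(F_\lambda\in O)}{\lambda^3}\ge-\inf_O\beta\cI,\qquad
\limsup_{\lambda\to\infty}\frac{\log\PP(F_\lambda\in K)}{\lambda^3}\le-\inf_K\beta\cI .
\]
For $u\in C_c^\infty(\R)$ the Fourier transform gives
\begin{equation}\label{logenergy}
\tfrac12[u]^2=-\iint\log|E-E'|\,du(E)\,du(E').
\end{equation}
So the first term of $\cI$ is the electrostatic energy of the excess charge. The second is the cost of moving charge past the edge.

We next consider a single level $t\in\R$. For $\nu\le t_+^2/4$ let $e_-\le e_+$ be the roots of $z^2-tz+\nu$, let $h_\nu(E)=E+\frac{\nu}{E-t}$, and introduce the complete elliptic integrals
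\begin{equation}\label{defrho}
\rho_t(\nu)=\frac1\pi\int_{-\infty}^t\sqrt{h_\nu(E)_+}\,dE,\qquad
\theta_t(\nu)=\int_t^{e_+}\sqrt{|h_\nu(E)|}\,dE .
\end{equation}
The second integral is oriented, so it is negative when $e_+<t$. The function $\rho_t$ is a decreasing bijection from $(-\infty,t_+^2/4]$ onto $[0,\infty)$.

\begin{theorem}\label{thm:count}
Let $\beta>0$ and $t\in\R$. The variables $\lambda^{-3/2}N_\beta(t\lambda)$ satisfy a large deviation principle on $[0,\infty)$ with scale $\lambda^3$ and good rate function $\beta I_t$, where
\[
I_t(\rho)=\frac{t\nu}{6}+\frac{\rho\,\theta_t(\nu)}{2},\qquad \nu=\rho_t^{-1}(\rho).
\]
\end{theorem}

Proposition \ref{prop:It} lists some properties of $I_t$. The value $I_1(0)=\frac1{24}$ agrees with the left tail of the Tracy--Widom $\beta$ law found in \cite{RRV}. Near the typical density, $I_1(\frac2{3\pi}+x)\sim\frac{\pi^2x^2}{2\log(1/|x|)}$. At the edge itself $I_0(\rho)=\frac\pi2\rho^2$, which gives the overcrowding estimate
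\[
\PP(N_\beta(0)\ge k)=\exp\big(-(\tfrac{\pi\beta}{2}+o(1))k^2\big),\qquad k\to\infty .
\]

Let us review the history of the problem. Corwin and Ghosal \cite{CG} conjectured a large deviation principle for the Airy point process in their study of the lower tail of the KPZ equation. The rate function was derived by Coulomb gas heuristics in \cite{CGKLT}, and \cite{KLD} develops the resulting predictions for general $\beta$. Tsai \cite{Tsai} treated the particular linear statistics needed for the KPZ equation. He localized (\ref{SAO}) to short intervals and added a constant drift to the noise on each of them. After obtaining partial bounds in \cite{Zhong1}, Zhong \cite{Zhong2} proved the full principle for $\beta=2$, and more generally for positive integer $\beta$. That is the closest earlier result. To our knowledge Theorem \ref{thm:main} is new for every other $\beta$. Its proof does not use \cite{Zhong2}.

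Forrester and Witte \cite{FW} used a log-gas argument to predict the probability of a prescribed number of points below a high level. Theorem \ref{thm:count} confirms that the electrostatic energy gives the leading order when this number is approximately a fixed multiple of $\lambda^{3/2}$. It does not address their lower order terms.

\medskip

Our last result concerns the finite ensemble. Its macroscopic large deviations were found by Ben Arous and Guionnet \cite{BAG}. For tail estimates on its edge eigenvalues see \cite{BBBK,Bas}. The following theorem covers all edge windows between those of \cite{RRV} and \cite{BAG}.

\begin{theorem}\label{thm:finite}
Let $\beta>0$, and suppose that $\lambda\to\infty$ and $\lambda M^{-2/3}\to0$. With $x_1,\dots,x_M$ as in (\ref{ens}), set
\[
F_{\lambda,M}(E)=\lambda^{-3/2}\,\#\{k: M^{1/6}(2\sqrt M-x_k)<\lambda E\}.
\]
Then $F_{\lambda,M}$ and $F_{\lambda,M}(t)$ satisfy the large deviation principles of Theorems \ref{thm:main} and \ref{thm:count}, respectively.
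\end{theorem}

The strategy comes from the work of Holcomb and Valk\'o \cite{HV} on the number of $\textup{Sine}_\beta$ points in one long interval. They observe that restarting the underlying phase diffusion changes the count by at most one. The count is therefore nearly a sum over independent blocks with frozen coefficients. They find the cost of a block by a Cameron--Martin--Girsanov tilt that oscillates together with the phase, and then optimize over the blocks.

Oscillating tilts are needed here as well. A slowly varying potential $V$ produces the profile $\frac1\pi\int\sqrt{(E-V(y))_+}\,dy$, which increases strictly once it is positive. The optimal profiles in Theorem \ref{thm:count} generally have a flat piece. Since we must control all levels simultaneously, we allow an arbitrary periodic tilt in each block. A sum rule (Proposition \ref{prop:sumrule}) shows that the total cost is at least $\beta\cI$, and an explicit multi-soliton tilt attains this cost in the limit.

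These two steps also draw on earlier ideas. Potentials with many solitons, and the functional (\ref{defER}) attached to them, come from the theory of Lax and Levermore \cite{LL}. The case of equality in our sum rule is an analogue of the representation of equilibrium measures by Buyarov and Rakhmanov \cite{BR}. For a different link between sum rules and large deviations see \cite{GNR}.

Section \ref{s:op} collects the properties of the operator that we need, and Section \ref{s:per} proves the sum rule. The two bounds of Theorem \ref{thm:main} are proved in Sections \ref{s:upper} and \ref{s:lower}. Sections \ref{s:finite} and \ref{s:count} contain the proofs of Theorems \ref{thm:finite} and \ref{thm:count}. The appendices deal with the rate functions.

\section{Properties of the operator corresponding to $\Airy$}\label{s:op}

Throughout the paper $n=\lambda^{3/2}$, so the scale is $n^2$. A \emph{test function} is a bounded measurable $\varphi$ with compact support, and $\langle\varphi,F\rangle=\int\varphi F\,dE$. The test functions form the dual of $L^1_{\rm loc}(\R)$.

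For an interval $J$ let $H_c(J)$ be the space of real, compactly supported $H^1(\R)$ functions that vanish outside $J$. If $g$ is measurable and locally bounded, then
\[
\q_g(\psi)=\int\psi'^2\,ds-2\int g\psi\psi'\,ds
\]
is the quadratic form of $-\frac{d^2}{ds^2}+g'$. It is unchanged if a constant is added to $g$. The \emph{index} of a form is the maximal dimension of a subspace on which it is negative definite. Let $N_J(g;E)$ be the index of $\q_g-E\|\cdot\|_2^2$ on $H_c(J)$. It counts the Dirichlet eigenvalues below $E$. When $g$ is a primitive of a function $V$ we also write $N_J[V](E)$.

By \cite[Section 2]{RRV}, the $\Lambda_k$ are the min-max values of the form of (\ref{SAO}), and compactly supported functions are dense in its domain. Substituting $s=\sqrt\lambda\,x$, we may therefore take
\begin{equation}\label{gn}
F_\lambda(E)=\frac1nN_{[0,\infty)}(g_n;E),\qquad g_n(s)=\frac{s^2}{2n}+\frac{2}{\sqrt{\beta n}}W(s),
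\end{equation}
with a standard Brownian motion $W$. In these units the noise is weak and the deterministic potential $s/n$ varies slowly.

The first proposition is the operator form of the coupling in \cite[Proposition 4]{HV}. It holds for all levels at once.

\begin{proposition}\label{prop:cut}
If $J$ is cut at $K$ points into intervals $J_0,\dots,J_K$, then for every $E$
\[
\sum_iN_{J_i}(g;E)\le N_J(g;E)\le K+\sum_iN_{J_i}(g;E).
\]
\end{proposition}
\begin{proof}
The functions vanishing at the cut points form a subspace of codimension $K$. On this subspace the form is the direct sum of the forms on the $H_c(J_i)$.
\end{proof}

For $J=[s_0,s_0+\ell]$ write $\|g\|_J=\sup_J|g-g(s_0)|$.

\begin{proposition}\label{prop:block}
Let $J$ be a compact interval of length $\ell$.
\begin{enumerate}
\item[(i)] $N_J(g;E)\le\ell(\sqrt{E_+}+\|g\|_J)$.
\item[(ii)] For a test function $\varphi$, the map $g\mapsto\langle\varphi,N_J(g;\cdot)\rangle$ is continuous in the sup-norm.
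\item[(iii)] Let $g$ be a primitive of a function $V\ge-C$, and let $\|\xi\|_J\le\delta\le\frac12$ and $|E|\le C$. With $C'=4C+2$ we have
\[
N_J[V](E-C'\delta)\le N_J(g+\xi;E)\le N_J[V](E+C'\delta).
\]
\end{enumerate}
\end{proposition}
\begin{proof}
We have
\[
\q_g(\psi)\ge\tfrac12\|\psi'\|_2^2-2\|g\|_J^2\|\psi\|_2^2,\qquad
|\q_{g+\xi}(\psi)-\q_g(\psi)|\le\|\xi\|_J(\|\psi'\|_2^2+\|\psi\|_2^2).
\]
The first inequality gives (i), by comparison with the eigenvalues $(\pi j/\ell)^2$ of the Dirichlet Laplacian. The two together show that each min-max value is continuous in $g$. Then (ii) follows from (i) and dominated convergence. In the setting of (iii) we have $\|\psi'\|_2^2\le\q_g(\psi)+C\|\psi\|_2^2$. Hence $|\q_{g+\xi}(\psi)-\q_g(\psi)|\le\delta(\q_g(\psi)+C+1)$ when $\|\psi\|_2=1$, which gives both bounds.
\end{proof}

The next lemma lets us discard the far part of the half-line. We state it in a form that also applies to the finite ensemble.

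\begin{lemma}\label{lem:tail}
Let $\xi$ be a random function and put $\omega_j=\|\xi\|_{[j,j+1]}$. Assume that the $\omega_j$ with even $j$ are independent, that the same holds for odd $j$, and that $\PP(\omega_j\ge x)\le Ce^{-cnx^2}$ for $x\geq0$. Let $T$ be the index on $H_c([S,\infty))$ of
\[
\int\Big(\frac14\psi'^2+\Big(\frac{s}{2n}-R\Big)\psi^2\Big)ds-2\int\xi\psi\psi'\,ds .
\]
For each $A>0$ there is a $Y_0=Y_0(A,R,c,C)$ such that $\EE e^{AnT}\le2$ whenever $n\ge1$ and $S\ge nY_0$.
\end{lemma}
\begin{proof}
With $\xi_j=\xi-\xi(j)$, summation by parts gives
\[
-2\int\xi\psi\psi'=\sum_j\Big(\xi_j(j+1)\psi(j+1)^2-2\int_j^{j+1}\xi_j\psi\psi'\Big).
\]
Since $\psi(j+1)^2\le\int_j^{j+1}(\psi^2+2|\psi\psi'|)$, the absolute value of the $j$th term is at most $\int_j^{j+1}(\frac18\psi'^2+(\omega_j+32\omega_j^2)\psi^2)$. Comparison with the Neumann problems on the unit intervals yields
\[
T\le\sum_{j\ge S-1}\#\Big\{i\ge0:\ \frac{\pi^2i^2}{8}<R-\frac j{2n}+\omega_j+32\omega_j^2\Big\}.
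\]
For large $Y_0$ we have $R-\frac j{2n}\le-\frac j{4n}\le-33$. The $j$th term then vanishes unless $\omega_j^2\ge\frac{j}{132n}$, and in that case it is at most $7\omega_j$. After increasing $Y_0$ we also have $14A\omega_j\le\frac c2\omega_j^2$ on this event. Applying the Cauchy--Schwarz inequality to the even and odd terms, we get
\[
\EE e^{AnT}\le\prod_{j\ge Y_0-1}\big(1+2Ce^{-cj/264}\big)^{1/2}.
\]
This is at most $2$ if $Y_0$ is large.
\end{proof}

The choice $\xi=\frac2{\sqrt{\beta n}}W$ satisfies the assumptions, and then $N_{[S,\infty)}(g_n;R)\le T$.

\section{Analysis of the cost of periodic potentials}\label{s:per}

All square roots are principal, and $\zeta=\sqrt{-z}$. Let $\cA$ be the real vector space of functions $w$ with the following properties. The function $w$ is analytic in the upper half-plane and continuous on its closure. Its derivative extends continuously to $\R$, except at finitely many points $e$, where it is $O(|z-e|^{-1/2})$. For large $|z|$ it is a convergent series in odd powers of $\zeta$, with real coefficients and finitely many positive powers.

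We write the boundary values as $w=\gamma-i\pi k$. Then $\gamma$ vanishes near $+\infty$ and $k$ vanishes near $-\infty$. Thus
\[
(w_1,w_2)=\int_\R\gamma_1\,dk_2
\]
is a well-defined bilinear form on $\cA$. The product $w_1w_2'$ has a Laurent expansion in $z$ at infinity, and $\res(w_1w_2')$ denotes the coefficient of $1/z$. One element of $\cA$ is
\[
w_*=-\tfrac23\zeta^3,\quad\text{with boundary values }-\Phi_*-i\pi F_*,\qquad\Phi_*(E)=\tfrac23(-E)_+^{3/2}.
\]
If $F(-\infty)=0$, the last term of (\ref{defI}) equals $\int\Phi_*\,dF$. We write $[\cdot,\cdot]$ for the bilinear form associated with $[\cdot]^2$.

\begin{lemma}\label{lem:res}
\begin{enumerate}
\item[(i)] For $w_1,w_2\in\cA$ we have $(w_1,w_2)-(w_2,w_1)=\res(w_1w_2')$.
\item[(ii)] If $w\in\cA$ and $w=O(1/\zeta)$ at infinity, then $[k,v]=-2\int\gamma\,dv$ for $v=k$ and for all $v\in C_c^\infty(\R)$.
\item[(iii)] If $w\in\cA$, $w=w_*+c_1\zeta^{-1}+c_3\zeta^{-3}+O(\zeta^{-5})$ and $k\in\cX$, then $2\cI(k)=-(w,w)-c_3$.
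\end{enumerate}
\end{lemma}
\begin{proof}
(i) Integrate $w_1w_2'$ over the boundary of a large half-disk. On the arc every Laurent term except the one with $1/z$ gives a real contribution. Hence $\int_\R\operatorname{Im}(w_1w_2')\,dE=-\pi\res(w_1w_2')$. The integrand is $-\pi(\gamma_1k_2'+k_1\gamma_2')$. As $k_1\gamma_2$ has compact support, integration by parts gives the claim.

(ii) By the Douglas formula, $[k,v]$ is $2\pi$ times the Dirichlet inner product of the bounded harmonic extensions of $k$ and $v$. The extension of $k$ is $-\frac1\pi\operatorname{Im}w$, and its outer normal derivative on $\R$ is $\gamma'/\pi$. Green's formula gives $[k,v]=2\int v\,d\gamma=-2\int\gamma\,dv$. There is no contribution from infinity, since $w'=O(|z|^{-3/2})$, nor from the inverse square root singularities.

(iii) Apply (ii) to $w-w_*$, and use $(w_*,w_*)=0$ and $\int\Phi_*dk=-(w_*,w)$. This gives
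\[
2\cI(k)=-(w-w_*,w-w_*)-2(w_*,w)=-(w,w)+(w,w_*)-(w_*,w).
\]
By (i) the last two terms add up to $\res(w\zeta)=-c_3$.
\end{proof}

Let $Q$ be a real, locally square integrable potential of period $\ell$. A bar denotes the average over a period. The integrated density of states is $k_Q(E)=\lim_m(m\ell)^{-1}N_{[0,m\ell]}[Q](E)$. Proposition \ref{prop:cut} shows that
\begin{equation}\label{ids}
0\le\ell k_Q-N_{[0,\ell]}[Q]\le1 .
\end{equation}
We say that $Q$ is \emph{finite-gap} if the spectrum of $-\frac{d^2}{ds^2}+Q$ on $\R$ has finitely many gaps. We use two classical facts.
\begin{enumerate}
\item[(a)] Finite-gap potentials of period $\ell$ are dense in $L^2[0,\ell]$; see \cite{MO}.
\item[(b)] The Floquet exponent $w_Q$ of a finite-gap potential belongs to $\cA$. Its boundary values are $\gamma_Q-i\pi k_Q$, where $\gamma_Q\ge0$ is the Lyapunov exponent, and
\begin{equation}\label{floquet}
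w_Q=\zeta+\frac{\overline Q}{2\zeta}-\frac{\overline{Q^2}}{8\zeta^3}+O(\zeta^{-5}).
\end{equation}
See \cite{Mar,JM}. (Membership in $\cA$ reflects the fact that $w_Q'^2$ is rational, with simple poles at the band edges.)
\end{enumerate}
For the constant potential $y$ the Floquet exponent is $\sqrt{y-z}$.

Suppose that near $s=ny$ the noise turns the potential $y$ into $Q_y$. The next identity compares the cost of doing so with the energy of the resulting profile.

\begin{proposition}\label{prop:sumrule}
Let $y\mapsto Q_y$, $y\in[0,Y]$, be a step function whose values are finite-gap potentials. Define
\[
F^y(E)=\int_y^Yk_{Q_x}(E)\,dx+F_*(E-Y).
\]
Then
\[
\frac18\int_0^Y\overline{(Q_y-y)^2}\,dy=\cI(F^0)+\int_0^Y\!\!\int_\R\gamma_{Q_y}\,dF^y\,dy\ \ge\ \cI(F^0).
\]
\end{proposition}
\begin{proof}
Consider
\begin{align*}
w^y&=\int_y^Yw_{Q_x}\,dx-\tfrac23(Y-z)^{3/2}\\
&=-\tfrac23(y-z)^{3/2}+\int_y^Y(w_{Q_x}-\sqrt{x-z})\,dx .
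\end{align*}
The first expression shows that $w^y\in\cA$ and that $\operatorname{Im}w^y=-\pi F^y$ on $\R$. Put $r(y)=\int_y^Y(\overline{Q_x}-x)dx$ and
\[
X=\frac18\int_0^Y\overline{(Q_y-y)^2}\,dy,\qquad Z=\int_0^Yr(y)\,dy,\qquad D=\int_0^Y(w_{Q_y},w^y)\,dy .
\]
By Fubini's theorem $Z=\int_0^Yy(\overline{Q_y}-y)dy$. The second expression for $w^y$ and (\ref{floquet}) give $(w^y)'=\sqrt{y-z}+\frac14r(y)\zeta^{-3}+O(\zeta^{-5})$. Multiplying by (\ref{floquet}) and using Lemma \ref{lem:res}(i), we get
\[
(w_{Q_y},w^y)-(w^y,w_{Q_y})=\tfrac18\overline{(Q_y-y)^2}-\tfrac14r(y).
\]
Since $(w^Y,w^Y)=0$, bilinearity yields
\[
(w^0,w^0)=\int_0^Y\big((w_{Q_y},w^y)+(w^y,w_{Q_y})\big)dy=2D-X+\tfrac14Z .
\]
The function $w^0$ has the form required in Lemma \ref{lem:res}(iii), with
\[
c_3=-\frac18\int_0^Y(\overline{Q_y^2}-y^2)\,dy=-X-\tfrac14Z .
\]
Therefore $2\cI(F^0)=2X-2D$. Finally $D\ge0$, because $\gamma_{Q_y}\ge0$ and $F^y$ is non-decreasing.
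\end{proof}

\section{The upper bound for the $\Airy$ process}\label{s:upper}

For a test function $\varphi$, a length $\ell\ge1$ and $y\in\R$ define $\Psi(g)=\langle\varphi,N_{[0,\ell]}(g;\cdot)\rangle$ and
\[
L_\ell(y)=\sup_{Q\in L^2[0,\ell]}\Big\{\langle\varphi,N_{[0,\ell]}[Q]\rangle-\frac\beta8\int_0^\ell(Q-y)^2ds\Big\}.
\]
This is finite by Proposition \ref{prop:block}(i). It is continuous in $y$, since $L_\ell(y)+\frac{\beta\ell}{8}y^2$ is convex.

\begin{proposition}\label{prop:laplace}
The limit $\cL(\varphi)=\lim_{n\to\infty} n^{-2}\log\EE e^{n^2\langle\varphi,F_\lambda\rangle}$ exists and is finite. For all sufficiently large $Y$,
\begin{equation}\label{laplace}
\cL(\varphi)=\lim_{\ell\to\infty}\frac1\ell\int_0^YL_\ell(y)\,dy\le\sup_{F\in\cX}\big(\langle\varphi,F\rangle-\beta\cI(F)\big).
\end{equation}
\end{proposition}
\begin{proof}
Let $\varphi$ be supported in $[-R,R]$. Take $Y\ge\max(R,Y_0)$, where $Y_0$ comes from Lemma \ref{lem:tail} with $A=\|\varphi\|_1$. Cut $[0,\infty)$ at $\ell,2\ell,\dots,K\ell$, where $K=\lceil nY/\ell\rceil$. By Proposition \ref{prop:cut} this changes $n^2\langle\varphi,F_\lambda\rangle$ by at most $nK\|\varphi\|_1$. The pieces are independent. The unbounded piece contributes a factor between $\frac12$ and $2$ to the expectation, by Lemma \ref{lem:tail} and Jensen's inequality.

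For $y\ge0$ let $i=\lfloor ny/\ell\rfloor$, and let $g_{n,y}(s)=g_n(i\ell+s)-g_n(i\ell)$ for $s\in[0,\ell]$. The mean of $g_{n,y}$ converges uniformly to $ys$. By Schilder's theorem, $g_{n,y}$ satisfies a large deviation principle with scale $n$ and rate function $\frac\beta8\int_0^\ell(g'-y)^2$. Proposition \ref{prop:block} shows that $\Psi$ is continuous and of at most linear growth. So Varadhan's lemma \cite[Theorem 4.3.1]{DZ} applies and gives
\[
\frac1n\log\EE e^{n\Psi(g_{n,y})}\to L_\ell(y).
\]
The left side is bounded uniformly in $n\geq1$ and $y\le Y+1$. We sum over the blocks and use dominated convergence. It follows that every limit point of $n^{-2}\log\EE e^{n^2\langle\varphi,F_\lambda\rangle}$ is within $Y\|\varphi\|_1/\ell$ of $\frac1\ell\int_0^YL_\ell$. This proves that both limits exist and are equal.

For the inequality fix $\ell$ and $\eps>0$. By fact (a) and the continuity of $\Psi$, for each $y$ some finite-gap potential comes within $\eps$ of the supremum $L_\ell(y)$. The same potential comes within $2\eps$ for all nearby $y$. Compactness provides a step function $Q_y$ which does so on all of $[0,Y]$. Let $F^0$ be its profile. Since $Y\ge R$, we have $\langle\varphi,F_*(\cdot-Y)\rangle=0$. Using (\ref{ids}), we obtain
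\[
\frac1\ell\int_0^YL_\ell\le\langle\varphi,F^0\rangle-\frac\beta8\int_0^Y\overline{(Q_y-y)^2}\,dy+\frac{Y(\|\varphi\|_1+2\eps)}{\ell}.
\]
Now apply Proposition \ref{prop:sumrule} and let $\ell\to\infty$.
\end{proof}

\begin{proof}[Proof of the upper bound in Theorem \ref{thm:main}]
It suffices to work along an arbitrary sequence $\lambda\to\infty$ with $\lambda\ge1$. We have $F_\lambda(j)\le\langle\mathbf 1_{[j,j+1]},F_\lambda\rangle$ and $\cL(\mathbf 1_{[j,j+1]})<\infty$. So for $A>0$ and each integer $j\ge1$ there is a $K_j$ with $\PP(F_\lambda(j)>K_j)\le e^{-n^2(A+j)}$ along the whole sequence. The set $\{F:F(j)\le K_j\text{ for all }j\ge1\}$ is compact by Helly's theorem. Hence the $F_\lambda$ are exponentially tight.

By \cite[Theorem 4.5.3]{DZ} and exponential tightness, the upper bound holds with the Legendre transform $\cL^*$ as rate function. Set $\cI=\infty$ outside $\cX$. Then $\cI$ is convex and lower semicontinuous on $L^1_{\rm loc}$, by Proposition \ref{prop:I}. From (\ref{laplace}) and convex duality we conclude that $\cL^*\ge(\beta\cI)^{**}=\beta\cI$.
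\end{proof}

\section{The lower bound for the $\Airy$ process}\label{s:lower}

We will raise the potential to a high constant $R$, which removes the spectrum below $R$. We then insert one soliton for each eigenvalue that we want.

Let $\kappa_1,\dots,\kappa_m$ be distinct positive numbers. For $s\in\R$ define a vector $\mathsf e$ and a positive definite matrix $\mathsf C$ by
\[
\mathsf e_i=\sqrt{2\kappa_i}\,e^{\kappa_is},\qquad \mathsf C_{ij}=\frac{\mathsf e_i\mathsf e_j}{\kappa_i+\kappa_j},
\]
and set
\[
\tau=\det(1+\mathsf C),\qquad p=-2(\log\tau)'',\qquad\psi=(1+\mathsf C)^{-1}\mathsf e .
\]
The function $p$ is a reflectionless potential of Kay and Moses \cite{KM}. It is classical \cite{KM,GGKM,ZF} that the negative spectrum of $-\frac{d^2}{ds^2}+p$ on $\R$ consists of the simple eigenvalues $-\kappa_i^2$, and that
\begin{equation}\label{trace}
p=-4\sum_i\kappa_i\psi_i^2,\qquad\int_\R p=-4\sum_i\kappa_i,\qquad\int_\R p^2=\frac{16}3\sum_i\kappa_i^3 .
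\end{equation}

\begin{lemma}\label{lem:sol}
Let $G_{ij}=\log\big|\frac{\kappa_i+\kappa_j}{\kappa_i-\kappa_j}\big|$ and $s_i=\kappa_i^{-1}\sum_{j\ne i}G_{ij}$. Then $|p|\le2\max_i\kappa_i^2$, and
\[
\int_\R s\,p(s)\,ds=-2\sum_{i\ne j}G_{ij},\qquad
\int_{-\infty}^s\psi_i^2\le e^{2\kappa_is},\qquad\int_s^\infty\psi_i^2\le e^{-2\kappa_i(s-s_i)}.
\]
\end{lemma}
\begin{proof}
Let $\mathsf K=\operatorname{diag}(\kappa_i)$ and $x=\psi^T\mathsf K^{-1}\mathsf e$. From $\mathsf{KC}+\mathsf{CK}=\mathsf e\mathsf e^T$ we get $2\psi^T\mathsf K^{-1}\mathsf C\psi=x^2$. As $\mathsf C\psi=\mathsf e-\psi$, this reads $2\sum_i\psi_i^2/\kappa_i=2x-x^2\le1$. The bound on $p$ follows from (\ref{trace}).

By the Cauchy determinant formula,
\[
\tau=\sum_{A\subset\{1,\dots,m\}}\tau_A,\qquad\tau_A=\exp\Big(2s\sum_{i\in A}\kappa_i-\sum_{i,j\in A,\ i\ne j}G_{ij}\Big).
\]
So $s(\log\tau)'-\log\tau$ tends to $0$ at $-\infty$ and to $\sum_{i\ne j}G_{ij}$ at $+\infty$. Its derivative is $-sp/2$, which gives the first moment.

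Since $\mathsf C'=\mathsf e\mathsf e^T$, the derivative of $(1+\mathsf C)^{-1}$ is $-\psi\psi^T$. By Cramer's rule the $i$th diagonal entry of $(1+\mathsf C)^{-1}$ is $\tau^{-1}\sum_{A\not\ni i}\tau_A$, which runs from $1$ to $0$. Hence
\[
\int_s^\infty\psi_i^2=\frac1\tau\sum_{A\not\ni i}\tau_A,\qquad\int_{-\infty}^s\psi_i^2=\frac1\tau\sum_{A\not\ni i}\tau_{A\cup\{i\}} .
\]
Both tail bounds follow, because $e^{2\kappa_i(s-s_i)}\le\tau_{A\cup\{i\}}/\tau_A\le e^{2\kappa_is}$ for $i\notin A$.
\end{proof}

Call $F\in\cX$ \emph{regular} if $F-F_*\in C_c^\infty(\R)$. For $E,E'<R$ put $\kappa=\sqrt{R-E}$, $\kappa'=\sqrt{R-E'}$ and
\begin{equation}\label{defG}
G(E,E')=\log\Big|\frac{\kappa+\kappa'}{\kappa-\kappa'}\Big|=-\log|E-E'|+2\log(\kappa+\kappa').
\end{equation}
This is the Green function of $\mathbb C\setminus[R,\infty)$. For a measure $\mu$ on $(-\infty,R)$ write $G\mu(E)=\int G(E,E')\,d\mu(E')$ and
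\begin{equation}\label{defER}
\cE_R(\mu)=\frac{R^3}{24}+\int\Big(\frac23\kappa^3-R\kappa\Big)d\mu+\frac12\int G\mu\,d\mu .
\end{equation}

\begin{lemma}\label{lem:energy}
Let $F$ be regular, with $F-F_*$ supported in $(-R_0,R_0)$, and let $\eps>0$. For all large $R$ there is an $\eta\in(0,1)$ such that the restriction $\mu$ of $dF$ to $(-\infty,R-\eta]$ satisfies
\[
\cE_R(\mu)\le\cI(F)+\eps,\qquad G\mu\le(R+\eps/3)\kappa\quad\text{on }[-R_0,R).
\]
\end{lemma}
\begin{proof}
Let $\mu_*$ be the restriction of $dF_*$ to $(-\infty,R)$. We claim that
\begin{equation}\label{Gstar}
G\mu_*=R\kappa-\tfrac23\kappa^3+\Phi_*\le R\kappa .
\end{equation}
To see the equality, extend $G\mu_*$ to $\mathbb C$ using $\kappa=\sqrt{R-z}$, and compare it with $\operatorname{Re}(R\kappa-\frac23\kappa^3+\frac23\zeta^3)$. Both functions are continuous, and both vanish on $[R,\infty)$ and at infinity. Off $[R,\infty)$ both have Laplacian $-2\pi\mu_*$. They agree by the maximum principle. The inequality holds since $(-E)_+\le\kappa^2$.

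Two beta integrals give $\int\kappa\,d\mu_*=R^2/8$ and $\int\kappa^3d\mu_*=R^3/16$. Together with (\ref{Gstar}) they show that $\cE_R(\mu_*)=0$. With $u=F-F_*$, expanding the quadratic functional gives
\[
\cE_R(\mu_*+du)=\int\Phi_*\,dF+\frac12\iint G\,du\,du .
\]
On bounded sets $\log(\kappa+\kappa')=\log(2\sqrt R)+O(1/R)$, and $\int du=0$. By (\ref{defG}) and (\ref{logenergy}) the right side tends to $\cI(F)$ as $R\to\infty$.

The same expansion shows that $G(du)$ is bounded on $[-R_0,R_0+1]$, uniformly for large $R$. On $(R_0+1,R)$ we integrate by parts, using $\partial_{E'}G=\frac{\kappa}{\kappa'(E-E')}$. In both ranges we find $|G(du)|\le C\kappa/\sqrt R$. With (\ref{Gstar}) this proves the second bound for $\mu_*+du$.

Finally, restricting this measure to $(-\infty,R-\eta]$ lowers its Green potential, and it changes $\cE_R$ by $o(1)$ as $\eta\to0$.
\end{proof}

\begin{proposition}\label{prop:tilt}
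Let $F$ be regular, $\eps\in(0,1)$ and $R_1>0$. There are a number $Y$ and potentials $V_n$ on $[0,\infty)$, bounded below uniformly in $n$, such that $V_n(s)=s/n$ for $s>nY$,
\begin{equation}\label{cost}
\limsup_{n\to\infty}\frac1{8n}\int_0^\infty\Big(V_n(s)-\frac sn\Big)^2ds\le\cI(F)+2\eps,
\end{equation}
and $\frac1nN_{[0,nY']}[V_n](E)\to F(E)$ for all $E\le R_1$ and $Y'\ge Y$.
\end{proposition}
\begin{proof}
Take $R>R_1+1$, $\eta$ and $\mu$ from Lemma \ref{lem:energy}, and set $Y=R+\eps$. For $1\le i\le m=\lfloor nF(R-\eta)\rfloor$ let $E_i$ be the smallest solution of $F(E_i)=i/n$. Put $\kappa_i=\sqrt{R-E_i}$, so that $\eta\le\kappa_i^2\le R+R_0$.

The measures $\frac1n\sum_i\delta_{E_i}$ converge weakly to $\mu$. Since $\mu$ has a bounded density, $E_{i+1}-E_i\ge c/n$. The points within distance $\delta$ of $E_i$ therefore contribute $O(\delta\log\frac1\delta)$ to $\frac1n\sum_{j\ne i}G_{ij}$, uniformly in $i$ and $n$. Away from the diagonal $G$ is uniformly continuous, so
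\begin{equation}\label{riemann}
\max_i\Big|\frac1n\sum_{j\ne i}G_{ij}-G\mu(E_i)\Big|\to0 .
\end{equation}
In particular $s_i\le n(R+\eps/2)$ for all $i$ once $n$ is large.

Let $p$ be the potential with these parameters, and let $\tilde p(s)=p(s-\sqrt n)$. By Lemma \ref{lem:sol} and (\ref{trace}), $\tilde p$ is bounded uniformly in $n$, and
\begin{equation}\label{outside}
\int_{\R\setminus[0,nY]}(1+|s|)\,|\tilde p(s)|\,ds\to0 .
\end{equation}
Define $V_n=R+\tilde p$ on $[0,nY]$ and $V_n(s)=s/n$ for $s>nY$.

Expand the square in (\ref{cost}). By (\ref{outside}) the integrals involving $\tilde p$ may be taken over $\R$, and the shift by $\sqrt n$ contributes $O(n^{-1/2})$. Using (\ref{trace}) and Lemma \ref{lem:sol}, we get
\begin{multline*}
\frac1{8n}\int_0^{nY}\Big(R-\frac sn+\tilde p\Big)^2ds\\
=\frac{R^3+\eps^3}{24}+\frac1n\sum_i\Big(\frac23\kappa_i^3-R\kappa_i\Big)+\frac1{2n^2}\sum_{i\ne j}G_{ij}+o(1).
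\end{multline*}
By (\ref{riemann}) and the continuity of $G\mu$ this converges to $\cE_R(\mu)+\eps^3/24$, which proves (\ref{cost}).

For $E\le R_1$ we have $N_\R[R+\tilde p](E)=\#\{i:E_i<E\}=nF(E)+O(1)$. On $(-\infty,0]$ and on $[nY,\infty)$ the form with potential $R+\tilde p$ is at least $(R-o(1))\|\psi\|_2^2$. This follows from (\ref{outside}) and $\|\psi\|_\infty^2\le\|\psi\|_2\|\psi'\|_2$. Also, $V_n\ge R$ on $[nY,nY']$. None of these three pieces has spectrum below $E$, so Proposition \ref{prop:cut} gives $N_{[0,nY']}[V_n](E)=nF(E)+O(1)$.
\end{proof}

\begin{proof}[Proof of the lower bound in Theorem \ref{thm:main}]
Let $O$ be open. By Proposition \ref{prop:I}(ii) it is enough to show that $\liminf n^{-2}\log\PP(F_\lambda\in O)\ge-\beta\cI(F)$ for every regular $F\in O$. There is an $r$ such that $O$ contains all profiles that are sufficiently close to $F$ uniformly on $[-r,r]$. Apply Proposition \ref{prop:tilt} with $R_1=r+1$, and define
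\[
v(s)=\frac{\sqrt{\beta n}}2\Big(V_n(s)-\frac sn\Big),\qquad
\frac{d\tilde\PP}{d\PP}=\exp\Big(\int v\,dW-\frac12\int v^2ds\Big).
\]
By the Cameron--Martin--Girsanov theorem, $\tilde W=W-\int_0^\cdot v$ is a Brownian motion under $\tilde\PP$. Moreover $g_n=\int_0^\cdot V_n+\xi$, where $\xi=\frac2{\sqrt{\beta n}}\tilde W$.

We claim that $\tilde\PP(F_\lambda\in O)\to1$. For a large fixed $Y'\ge Y$, Lemma \ref{lem:tail} shows that $N_{[nY',\infty)}(g_n;r)=0$ with $\tilde\PP$-probability tending to one. Cut $[0,nY']$ into $O(\sqrt n)$ intervals $J$ of length at most $\sqrt n$. With probability tending to one, $\|\xi\|_J\le n^{-1/8}$ for all of them. On these events Propositions \ref{prop:cut} and \ref{prop:block}(iii) give, for $|E|\le r$ and $\delta=Cn^{-1/8}$,
\[
N_{[0,nY']}[V_n](E-\delta)-C\sqrt n\le nF_\lambda(E)\le N_{[0,nY']}[V_n](E+\delta)+C\sqrt n .
\]
So $F_\lambda(E)\to F(E)$ in $\tilde\PP$-probability. The functions are monotone and $F$ is continuous, so the convergence is uniform on $[-r,r]$. This proves the claim.

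The event $\int v\,d\tilde W\le0$ has $\tilde\PP$-probability at least $\frac12$. Hence
\begin{align*}
\PP(F_\lambda\in O)&=\tilde\EE\Big[\mathbf 1(F_\lambda\in O)\,e^{-\int v\,d\tilde W-\frac12\int v^2}\Big]\\
&\ge\big(\tfrac12-o(1)\big)\exp\Big(-\frac{\beta n}8\int\Big(V_n-\frac sn\Big)^2ds\Big).
\end{align*}
Use (\ref{cost}) and let $\eps\to0$. The lower bound and exponential tightness also imply that $\cI$ is a good rate function \cite[Lemma 1.2.18]{DZ}.
\end{proof}

\section{The edge deviation for the Gaussian $\beta$-ensemble}\label{s:finite}

We show that the blocks of the tridiagonal model have the same large deviations as those of (\ref{gn}).

\begin{proof}[Proof of Theorem \ref{thm:finite}]
Let $d=(n/M)^{1/3}$, so that $d\to0$. By \cite{DE}, $nF_{\lambda,M}$ has the law of the eigenvalue counting function of $\mathsf A=d^{-2}(2-\mathsf T)$. Here $\mathsf T$ is a symmetric tridiagonal $M\times M$ matrix with independent entries
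\[
\mathsf T_{jj}=b_j\sim N\Big(0,\frac2{\beta M}\Big),\qquad\mathsf T_{j,j+1}=a_j\sim\frac{\chi_{\beta(M-j)}}{\sqrt{\beta M}}.
\]
Let $a_0$ be a further independent variable given by the same formula. For $r\ge1$ we have $0\le\sqrt r-\EE\chi_r=O(r^{-1/2})$, and
\begin{equation}\label{chi}
\log\EE e^{x(\chi_r-\EE\chi_r)}\ \begin{cases}\le x^2/2&\text{for all }x,\\ =(\frac14+o(1))x^2&\text{if }r\to\infty,\ x/\sqrt r\to0.\end{cases}
\end{equation}
Indeed, the second derivative in $x$ is the variance of the density proportional to $y^{r-1}e^{xy-y^2/2}$. The logarithm of this density has second derivative $-1-(r-1)/y^2$. So the variance is at most $1$ by the Brascamp--Lieb inequality, and in the second regime it tends to $\frac12$ by Laplace's method.

\emph{Step 1: removing exceptional entries.} Let $m=\lfloor M/2\rfloor$. Deleting row and column $m$ changes the counting function by at most one and leaves two diagonal blocks. In the lower block call an entry bad if $a_j>0.8$ or $b_j>0.1$, and replace bad entries by $0$. This block of $\mathsf T$ then has no eigenvalue above $1.7$. It contributes nothing below the level $0.3d^{-2}$.

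For the upper block we identify a vector with the piecewise linear function $\psi$ such that $\psi(jd)=\psi_j$, where $\psi_0=\psi_m=0$. A direct computation gives
\begin{equation}\label{discrete}
d\,\psi^T(\mathsf A-E)\psi=\int\Big(a(s)-\frac{Ed^2}6\Big)\psi'^2-2\int g\psi\psi'-E\int\psi^2,
\end{equation}
where
\[
a(s)=a_{\lfloor s/d\rfloor},\qquad g(s)=\frac1d\sum_{1\le j\le s/d}(2-a_{j-1}-a_j-b_j).
\]
For $j<m$ call $a_j$ bad if $|a_j-\sqrt{1-j/M}|>d$. In that case replace it by $\sqrt{1-j/M}$ in $a(s)$, leaving $g$ unchanged. Let $n\hat F(E)$ be the index of the modified form (\ref{discrete}).

Each replacement has rank at most two. There are at most $2M$ entries, and they are bad independently, with probability at most $2e^{-cMd^2}$ each. So the probability of at least $\eps n$ bad entries is at most $(4Me^{-cMd^2})^{\eps n}$. Since $Md^2=n/d\ge M^{1/3}$, this is at most $e^{-c'\eps n^2/d}$. Hence $\hat F$ and $F_{\lambda,M}$ are exponentially equivalent at scale $n^2$.

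\emph{Step 2: the far part.} The jump of $\EE g$ at $jd$ is at least $d\cdot(j-\frac12)d/n$. It equals $d\cdot(jd/n+o(1))$ uniformly for $jd=O(n)$. Put $\xi=g-\EE g$, and extend it as a constant beyond the last site. It is a sum of three processes with independent centered increments. By (\ref{chi}) and Doob's inequality,
\begin{equation}\label{maximal}
\PP\big(\|\xi\|_{[s,s+\delta]}\ge x\big)\le6\exp\Big(-\frac{cnx^2}{\delta+d}\Big).
\end{equation}
Thus $\xi$ satisfies the assumptions of Lemma \ref{lem:tail}. For $E=R$ and large $n$, the modified form dominates the form of that lemma on piecewise linear functions supported in $[nY_0,md]$. Here we use $a(s)\ge2^{-1/2}-d$ and $\int_{jd}^{(j+1)d}\psi^2\le\frac d2(\psi_j^2+\psi_{j+1}^2)$. So the far part is controlled as before.

\emph{Step 3: one block.} Fix $\varphi$, $\ell$ and a large $Y$. Impose $\psi_j=0$ at every $\lfloor\ell/d\rfloor$th site, until $nY$ is passed. Each condition changes the index by at most one, and the resulting pieces depend on disjoint sets of entries. Consider the block containing $ny$. We translate it and stretch it by a factor $1+o(1)$ onto $[0,\ell]$, and we normalize $g$ to vanish at its left end.

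On this block $\EE g\to ys$ and $a(s)\to1$ uniformly. Take a fixed partition of $[0,\ell]$ into intervals of lengths $\delta_l$, and let $\Delta_l$ be the increments of $\xi$ over them. Then (\ref{chi}) gives
\[
\frac1n\log\EE\exp\Big(n\sum_lx_l\Delta_l\Big)\to\frac2\beta\sum_lx_l^2\delta_l,
\]
which is the value for $\frac2{\sqrt{\beta n}}W$. By the G\"artner--Ellis theorem the increments have the same large deviations as the Brownian ones. By (\ref{maximal}), linear interpolations along fine partitions are exponentially good approximations of $\xi$. Consequently \cite[Theorem 4.2.16]{DZ}, $g$ satisfies the same large deviation principle in the sup-norm as $g_{n,y}$ in Section \ref{s:upper}.

Let $\hat\Psi$ be the integral of $\varphi(E)$ against the index of the block. The proof of Proposition \ref{prop:block}(i) gives $|\hat\Psi|\le C(1+\|g\|_{[0,\ell]})$. Suppose that along some sequence of realizations $g$ converges uniformly to a continuous $g_\infty$. Then the form of the block differs from $\q_{g_\infty}-E\|\cdot\|_2^2$ by $o(1)\|\psi\|_{H^1}^2$. The piecewise linear functions form subspaces of $H_c([0,\ell])$ that approximate each of its elements. So the index converges to $N_{[0,\ell]}(g_\infty;E)$ unless $E$ is an eigenvalue, and $\hat\Psi\to\Psi(g_\infty)$.

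The sublevel sets in Schilder's theorem are compact, so $\hat\Psi$ and $\Psi(g)$ are exponentially equivalent at scale $n$. The linear bound and (\ref{maximal}) give the moment condition in Varadhan's lemma. We conclude that $\frac1n\log\EE e^{n\hat\Psi}\to L_\ell(y)$, boundedly in $y$.

\emph{Step 4: conclusion.} Summing over the blocks as in Proposition \ref{prop:laplace}, we find $n^{-2}\log\EE e^{n^2\langle\varphi,\hat F\rangle}\to\cL(\varphi)$. Exponential tightness follows as in Section \ref{s:upper}. By Theorem \ref{thm:main} and Varadhan's lemma,
\[
\cL(\varphi)=\sup_F\big(\langle\varphi,F\rangle-\beta\cI(F)\big).
\]
The quantity being maximized is at most $\frac12\cL(2\varphi)-\frac\beta2\cI(F)$, and $\cI$ is good and strictly convex. So there is a unique maximizer $F^\varphi$. For $|x|\le1$ the maximizers $F^{\varphi+x\varphi_1}$ stay in a compact set, and hence converge to $F^\varphi$ as $x\to0$. It follows that $\cL$ is G\^ateaux differentiable.

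An exponentially tight family on a locally convex space, whose limiting logarithmic moment generating function $\cL$ is finite and G\^ateaux differentiable, satisfies the large deviation principle with rate function $\cL^*$ \cite[Corollary 4.6.14]{DZ}. Here $\cL^*=\beta\cI$. This proves the statement for $\hat F$, and by Step 1 for $F_{\lambda,M}$. The statement for $F_{\lambda,M}(t)$ follows by the contraction in the next section.
\end{proof}

\section{From the profile to a single level}\label{s:count}

\begin{proof}[Proof of Theorem \ref{thm:count}]
By Proposition \ref{prop:I}(i), the map $F\mapsto F(t)$ is continuous at every $F$ with $\cI(F)<\infty$. This is enough for the contraction principle \cite[Theorem 4.2.1 and the remarks after it]{DZ}. It remains to show that
\[
\min\{\cI(F):F\in\cX,\ F(t)=\rho\}=I_t(\rho).
\]

Let $\nu=\rho_t^{-1}(\rho)$ and $\theta=\theta_t(\nu)$. We have $h_\nu(E)=(E-e_-)(E-e_+)/(E-t)$ and $e_-\le t\wedge e_+$. Thus $h_\nu$ is positive on the bands $(e_-,t\wedge e_+)$ and $(t\vee e_+,\infty)$, and non-positive outside their closures. Define $w\in\cA$ by
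\[
w'(z)=\frac{\sqrt{e_--z}\,\sqrt{e_+-z}}{\sqrt{t-z}},
\]
taking the primitive which is odd in $\zeta$ at infinity. There $w'=\zeta\big(1+\frac{\nu}{\zeta^2(\zeta^2+t)}\big)^{1/2}$, so
\begin{equation}\label{wexp}
w=w_*+\frac\nu\zeta-\frac{t\nu}{3\zeta^3}+O(\zeta^{-5}).
\end{equation}

Write $w=-\Phi-i\pi F$ on $\R$. On the bands $w'=-i\sqrt{h_\nu}$. To the left of $e_-$ we have $w'=\sqrt{|h_\nu|}$, and between the bands $w'=\operatorname{sgn}(e_+-t)\sqrt{|h_\nu|}$. It follows that
\[
F(E)=\frac1\pi\int_{-\infty}^E\sqrt{h_\nu(x)_+}\,dx,\qquad F(t)=\rho .
\]
It also follows that $\Phi=\theta$ on the first band and $\Phi=0$ on the second, while
\begin{equation}\label{EL}
\Phi\ge\theta\ \text{ on }(-\infty,t),\qquad\Phi\ge0\ \text{ on }(t,\infty).
\end{equation}
In particular $-(w,w)=\int\Phi\,dF=\theta\rho$. Lemma \ref{lem:res}(iii) and (\ref{wexp}) give $\cI(F)=\frac12\theta\rho+\frac16t\nu=I_t(\rho)$.

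To see that $F$ is optimal, let $\tilde F$ be regular, and put $u=F-F_*$ and $\tilde u=\tilde F-F_*$. We use the convexity of $[\cdot]^2$, then Lemma \ref{lem:res}(ii) for $w-w_*$, and then (\ref{EL}):
\begin{align}
\cI(\tilde F)-\cI(F)&\ge\tfrac12[u,\tilde u]-\tfrac12[u,u]+\int\Phi_*\,d(\tilde F-F)\notag\\
&=\int\Phi\,d\tilde F-\int\Phi\,dF\ \ge\ \theta\,(\tilde F(t)-\rho).\label{subgrad}
\end{align}
By Proposition \ref{prop:I} the resulting inequality extends to every $\tilde F$ with $\cI(\tilde F)<\infty$. Taking $\tilde F(t)=\rho$ finishes the proof.
\end{proof}

\section*{Appendix A: Basic facts about $\cI$}

\begin{proposition}\label{prop:I}
\begin{enumerate}
\item[(i)] The function $\cI$ is lower semicontinuous and convex on $\cX$, and strictly convex where it is finite. If $\cI(F)<\infty$, then $F$ is continuous and $F(-\infty)=0$.
\item[(ii)] If $\cI(F)<\infty$, then there are regular $F_j\to F$ with $\cI(F_j)\to\cI(F)$.
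\end{enumerate}
\end{proposition}
\begin{proof}
(i) Convexity is clear, and lower semicontinuity follows from Fatou's lemma. A jump of $F$ makes the first term of (\ref{defI}) infinite, and $F(-\infty)>0$ makes the second infinite. Two distinct profiles of finite rate therefore cannot differ by a constant. This gives strict convexity.

(ii) Let $u=F-F_*$. For $r>1$ let $f_r(E)$ equal $1$ for $|E|\le r$, equal $2-\log|E|/\log r$ for $r\le|E|\le r^2$, and vanish otherwise. Extending $f_r$ radially to the half-plane shows that $[f_r]^2\le2\pi^2/\log r$. For $K>0$ put
\[
\tilde u=\min\big(\max(u,-Kf_r),Kf_r\big),\qquad\tilde F=F_*+\tilde u .
\]
If $r$ is large in terms of $K$, then $(F_*-Kf_r)_+$ and $F_*+Kf_r$ are non-decreasing. Since $F\geq0$, it follows that $\tilde F\in\cX$. We have $\tilde F\le F$ on $(-\infty,0]$ and $[\tilde u]^2\le[u]^2+2K^2[f_r]^2$. Letting $r\to\infty$ and then $K\to\infty$ reduces the claim to compactly supported $u$.

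For such $u$, take a smooth probability density $\sigma$ supported in $[0,\delta]$, and let $\tilde F=F_*+u*\sigma$. Because $F_*'$ is non-decreasing, $\tilde F'\ge F_*'-F_*'*\sigma\ge0$. So $\tilde F$ is regular. Moreover $[u*\sigma]\le[u]$, and $\tilde F=F*\sigma\le F$ on $(-\infty,0]$. Thus $\cI(\tilde F)\le\cI(F)$. Let $\delta\to0$ and use lower semicontinuity.
\end{proof}

\section*{Appendix B: Properties of $I_t$}

\begin{proposition}\label{prop:It}
The function $\rho_t$ is a continuous decreasing bijection from $(-\infty,t_+^2/4]$ onto $[0,\infty)$. The function $I_t$ is strictly convex, and $I_t'(\rho)=\theta_t(\rho_t^{-1}(\rho))$ for $\rho>0$. Furthermore
\[
I_t(0)=\frac{t_+^3}{24},\qquad I_0(\rho)=\frac\pi2\rho^2,\qquad
\lim_{x\to0}\frac{I_1(\frac2{3\pi}+x)}{x^2/\log(1/|x|)}=\frac{\pi^2}2 .
\]
\end{proposition}
\begin{proof}
For $E<t$ the value $h_\nu(E)$ is strictly decreasing in $\nu$, and it tends to $\infty$ as $\nu\to-\infty$. It is positive for some $E<t$ exactly when $\nu<t_+^2/4$. With dominated convergence this gives the first claim and the value of $I_t(0)$.

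Strict convexity is inherited from $\cI$, since the constrained minimum is attained. By (\ref{subgrad}), $\theta_t(\nu)$ is a subgradient of $I_t$ at $\rho_t(\nu)$. It is continuous in $\nu$, so it is the derivative. For $t=0$ the function $h_\nu$ is odd, so $\theta_0=\pi\rho_0$ and $I_0(\rho)=\frac\pi2\rho^2$.

Finally let $t=1$ and $\nu\to0$. Then $e_-\sim\nu$ and $e_+=1-e_-$. Substituting $y=1-E$ in (\ref{defrho}) gives $\theta_1(\nu)\sim-\frac\pi2\nu$ and
\[
\rho_1'(\nu)=-\frac1{2\pi}\int_{e_-\vee0}^{e_+}\frac{dy}{\sqrt{y(y-e_-)(e_+-y)}}\sim-\frac1{2\pi}\log\frac1{|\nu|}.
\]
Hence $x=\rho_1(\nu)-\frac2{3\pi}\sim-\frac{\nu}{2\pi}\log\frac1{|\nu|}$, and $I_1'(\frac2{3\pi}+x)\sim\pi^2x/\log(1/|x|)$. Integrating from $I_1(\frac2{3\pi})=0$ gives the limit.
\end{proof}

\end{document}
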